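\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\waste}{\mathrm{waste}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}

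\title{Beyond Acceleration for Parallel and Distributed Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Accelerated first-order methods solve flow problems to accuracy $\eps$ in $\tO(1/\eps)$ parallel steps. Interior point methods depend only logarithmically on $\eps$, but their step count grows polynomially with the graph. We give a Newton-type method that needs $\tO(1/\sqrt\eps)$ steps, each consisting of $O(1)$ Laplacian solves.

In every directed graph, it finds in $\tO(1/\sqrt\eps)$ depth and $\tO(m/\sqrt\eps)$ work either a cut that refutes a given demand, or a feasible flow that meets the demand of every vertex up to $\eps$ times its degree. This yields $(1+\eps)$-maximum flow in $\tO(1/\sqrt{\eps\Phi})$ depth on directed and undirected graphs of conductance $\Phi$. On arbitrary undirected graphs we obtain depth $\tO(\sqrt{h/\eps})$ for $s$-$t$ flows of average path length $h$, and depth $\tO(\sqrt{\Lambda/\eps})$ for transshipment, where $\Lambda$ is the ratio of the maximum to the average edge load of an optimal flow. All results have CONGEST and HYBRID versions.

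\smallskip

The underlying theorem holds for any constraint matrix. A point of the central path of a box-constrained linear program, with all slacks at least $\sigma$, can be computed to accuracy $\delta\le\sigma$ by $O(\sigma^{-1/2}\log(1/\delta))$ weighted least-squares problems. This bound is independent of the dimension.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

How does the parallel complexity of a flow problem grow with the accuracy that we ask for? For maximum flow and transshipment on undirected graphs, a long line of work has reduced the depth of a $(1+\eps)$-approximation to $\tO(\eps^{-1})$, with $\tO(\eps^{-1}m)$ work.\footnote{The graph has $n$ vertices and $m$ edges, and $\tO$ hides factors polynomial in $\log n$.} This bound is due to Grunau, Kyng and Zuzic~\cite{GKZ25}. It is the natural limit of their approach, because $1/\eps$ is the optimal rate of first-order methods for bilinear games~\cite{OX21}. Interior point methods avoid the polynomial dependence on $\eps$, but they have depth $\tO(\sqrt n)$~\cite{BGJV25}.

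In this paper we obtain the dependence $\eps^{-1/2}$. Our main result on flows applies to every directed graph. Below, $B$ is the incidence matrix, $\deg(v)$ is the total capacity of the arcs incident to $v$, and $\partial^+S$ is the set of arcs leaving $S$. All graph algorithms are randomized and succeed with high probability.

\begin{theorem}\label{thm:flowcut}
There is a PRAM algorithm with $\tO(\eps^{-1/2})$ depth and $\tO(\eps^{-1/2}m)$ work that, given a directed graph with capacities $u$ and a demand $d$, returns one of the following:
\begin{itemize}
\item a violated cut, that is, a set $S\subseteq V$ with $d(S)>u(\partial^+S)$;
\item a flow $0\le f\le u$ with $|d_v-(Bf)_v|\le\eps\deg(v)$ at every vertex $v$.
\end{itemize}
\end{theorem}

Flow-or-cut routines of this kind are the workhorse of local clustering and expander decomposition. They are usually implemented by push-relabel with $\tO(1/\eps)$ levels~\cite{HRW17,SW19}. An algorithm that moves information by one hop per step cannot beat $1/\eps$, since on a path one unit of supply has to be spread over $\Omega(1/\eps)$ vertices. At the other end of the scale, for unit capacities, integral demands and $\eps=1/(3m)$, Theorem~\ref{thm:flowcut} decides feasibility exactly, and it recovers the classical $\tO(\sqrt m)$ bound of interior point methods.

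The guarantee holds at every vertex, so it implies a multiplicative guarantee on congestion.

\begin{theorem}\label{thm:maxflow}
On directed or undirected graphs of conductance $\Phi>0$, there is a PRAM algorithm for $(1+\eps)$-approximate maximum flow with $\tO((\eps\Phi)^{-1/2})$ depth and $\tO((\eps\Phi)^{-1/2}m)$ work. It returns a flow that routes the demand exactly and a cut that certifies the approximation ratio.
\end{theorem}

On expanders this is a quadratic improvement of the depth in~\cite{GKZ25}. Expansion of the graph can be replaced by a property of the optimal solution.

\begin{theorem}\label{thm:general}
There are PRAM algorithms for the following tasks on arbitrary undirected graphs. In both cases the work is $m$ times the depth bound.
\begin{enumerate}
\item[(a)] Given $h\in[1,n]$, find in $\tO(\sqrt{h/\eps})$ depth a feasible $s$-$t$ flow of value at least $(1-\eps)F_h$. Here $F_h$ is the largest value of a feasible $s$-$t$ flow whose paths have at most $h$ edges on average.
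\item[(b)] Given edge lengths $c$, find in $\tO(\eps^{-1/2})$ depth a transshipment solution of cost at most $\OPT+\eps\norm{f^*}_\infty\norm{c}_1$, where $f^*$ is any optimal flow. Hence depth $\tO(\sqrt{\Lambda/\eps})$ gives a $(1+\eps)$-approximation whenever $\norm{f^*}_\infty\norm{c}_1\le\Lambda\cdot\OPT$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:distributed}
Each depth bound $\tO(T)$ in Theorems~\ref{thm:flowcut}--\ref{thm:general} can be replaced by $T n^{o(1)}(D+\sqrt n)$ rounds of CONGEST, where $D$ is the hop diameter of the network, or by $Tn^{o(1)}$ rounds of HYBRID.
\end{theorem}

All these results come from one optimization method, which uses no graph structure. Its simplest consequence is a dimension-free bound for linear programming.

\begin{theorem}\label{thm:lp}
Let $A$ be any matrix with $N$ columns, let $w\in\R^N_{>0}$, and let $x^*$ minimize
\[
\inner{c,x}-\sum_i w_i\ln(1-x_i^2)\qquad\text{subject to}\qquad Ax=b,\quad x\in(-1,1)^N .
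\]
Suppose we are given $0<\delta\le\sigma\le1/4$ with $\norm{x^*}_\infty\le1-\sigma$. Then a deterministic algorithm finds $z$ with $\sum_iw_i(z_i-x_i^*)^2\le\delta^2\sum_iw_i$ by solving $O(\sigma^{-1/2}\log(1/\delta))$ weighted least-squares problems over $\{x:Ax=b\}$. The hidden constant is absolute.
\end{theorem}

At the point of the central path with average duality gap $\eps$, the slacks are $\Omega(\eps)$ as long as the reduced costs there are bounded. So Theorem~\ref{thm:lp} is a $1/T^2$ rate of convergence, up to a logarithmic factor, where first-order methods have rate $1/T$. Proposition~\ref{prop:l1} gives the same rate for $\ell_1$ regression.

\textbf{What is not proved.} We do not obtain $\tO(\eps^{-1/2})$ depth with multiplicative error on all instances of maximum flow or transshipment. Up to logarithmic factors, our bounds improve on~\cite{GKZ25} when $\eps$ is below $\Phi$, $1/h$ or $1/\Lambda$, respectively. We leave open whether these parameters can be removed. Theorem~\ref{thm:general} returns only primal solutions. The distributed bounds inherit randomization and a factor $n^{o(1)}$ from the Laplacian solvers.

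\textbf{Maximum flow.} The column of $B$ for an arc $e=(a,b)$ is $1_a-1_b$. A \emph{demand} is a vector $d\in\R^V$ with zero sum. As in~\cite{GKZ25}, maximum flow means minimizing the congestion:
\[
\textbf{Primal:}\ \ \min_{f\ge0}\ \norm{f/u}_\infty:\ Bf=d,
\qquad\qquad
\textbf{Dual:}\ \ \max_{\emptyset\ne S\subsetneq V}\ \frac{d(S)}{u(\partial^+S)} .
\]
Let $\vol(S)=\sum_{v\in S}\deg(v)$. The \emph{conductance} is the minimum of $u(\partial^+S)/\min\{\vol(S),\vol(V\setminus S)\}$. For Theorem~\ref{thm:maxflow} we replace an undirected edge by two opposite arcs, which preserves the optimum and halves the conductance.

For Theorem~\ref{thm:general} we instead orient the edges arbitrarily and allow negative flow. An $s$-$t$ flow satisfies $Bf=\val(f)(1_s-1_t)$. It is feasible if $|f|\le u$, and its average path length is at most $h$ if $\norm{f}_1\le h\cdot\val(f)$.

\textbf{Transshipment.} Here we minimize $\sum_ec_e|f_e|$ subject to $Bf=d$. The quantity $\OPT/\norm{c}_1$ is the length-weighted average load of an edge, so $\Lambda$ bounds the ratio of the maximum load to the average load. For example, $\Lambda=O(1)$ when uniform mass is moved from one half of a square grid to the other. For a single shortest path, $\Lambda$ is typically large.

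\textbf{Related work.} Sherman~\cite{She17} obtained the $1/\eps$ dependence for sequential undirected maximum flow, and Jambulapati and Tian~\cite{JT23} refined his method for box-simplex games. The algorithms of~\cite{GKZ25} combine this method with cost approximators based on~\cite{RGH22,AKL24}. Sequentially, both problems can now be solved exactly in almost-linear~\cite{CKL22} and even near-linear time~\cite{NL26}, so our contribution concerns depth and round complexity.

Daitch and Spielman~\cite{DS08} solve flow problems with $\tO(\sqrt m)$ Laplacian systems. Reweighted least squares solves $\ell_1$ and $\ell_\infty$ problems with $m^{1/3}\mathrm{poly}(1/\eps)$ systems~\cite{CKM11,EV19}. The box-constrained Newton method~\cite{CMTV17} is dimension-free, but its iteration count is linear in the $\ell_\infty$ radius, which corresponds to $1/\eps$.

The closest precursor of our rate is the unit-capacity flow algorithm of Kathuria, Liu and Sidford~\cite{LS20,KLS20}; see also~\cite{AMV20}. It reduces the remaining flow value to $F=m^{1/3}$ in about $\sqrt{m/F}$ iterations, so a square-root dependence on an additive error already appears there. Each of those iterations solves a nonlinear $\ell_2$-$\ell_p$ flow problem with a sequential algorithm. We need only linear systems, and we converge linearly to an unperturbed center, which gives the guarantee at every vertex.

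The idea of letting a few coordinates misbehave and charging the damage to an energy goes back to M\k{a}dry~\cite{Mad13}. Our step can be read as Douglas--Rachford splitting~\cite{LM79} with a varying diagonal metric and a momentum term. Inertia was combined with Newton dynamics in~\cite{AABR02}. Our analysis uses self-concordance~\cite{NN94} in one dimension, and its potential function follows the pattern of Nesterov's accelerated methods~\cite{Nes04}.

\section{Technical Overview}

Let
\[
\beta(z):=-\ln(1-z^2),\qquad \psi(z):=\beta'(z)=\frac1{1-z}-\frac1{1+z},\qquad \ell(z):=\psi'(z)^{-1/2}.
\]
The local scale $\ell(z)$ is the slack $1-|z|$, up to a factor $\sqrt2$. Finding a point of the central path means finding a primal-dual feasible pair $(x,y)$ with $y_i=\psi(x_i)$ for all $i$. If the slacks are at least $\sigma$, then $x_i$ and $\sigma y_i$ both lie in $[-1,1]$.

A Newton step moves $(x_i,\sigma y_i)$ along the tangent of this curve, by $\rho_i\cdot(\ell,\sigma/\ell)$ for some number $\rho_i$. The tangent is accurate only when $|\rho_i|$ is small. The analysis controls the sum over $i$ of the product of the two displacements, which is $\sigma\sum_i\rho_i^2$. Forcing every $\rho_i$ to be small through this sum is what costs $\sqrt N$ steps.

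We take longer steps, and simply \emph{reject} the step in each coordinate with $|\rho_i|>1/2$. A rejection creates an error of about $(\ell+\sigma/\ell)|\rho_i|$. This can be $1/\sigma$ times the product $\sigma\rho_i^2$ that has to pay for it, so rejection alone suggests $1/\sigma$ steps.

To do better, we put $\theta:=\sqrt\sigma$ and tilt the direction to $(\ell+\theta,\sigma/\ell+\theta)$. The product now exceeds $\theta(\ell+\sigma/\ell)\rho_i^2$, and the ratio drops to $1/\theta$. The tilt takes us off the curve by the first-order amount $\theta\rho_i$, which would be too expensive as an error. We therefore store it as a \emph{velocity} and subtract it in the next step. The first-order terms then telescope into a kinetic energy, and only second-order errors remain. The whole analysis reduces to an inequality for a single coordinate (Lemma~\ref{lem:step}), which is why the dimension does not appear.

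\textbf{Notation and assumptions.} Products, quotients and functions of vectors are entrywise. We write $\inner{x,y}_w=\sum_iw_ix_iy_i$ and $\norm{x}_w^2=\inner{x,x}_w$. Graphs are connected when directions are ignored. Capacities and lengths lie in $\{1,\dots,n^{O(1)}\}$, and $n^{-O(1)}\le\eps\le1/2$. Demands are nonzero, integral and polynomially bounded, except in Theorem~\ref{thm:flowcut}, where they are arbitrary. Arithmetic operations, including square roots, have unit cost. We will use
\begin{equation}\label{eq:basic}
\frac1{1-|z|}-1\le|\psi(z)|\le\frac1{1-|z|},\qquad
\frac{1-|z|}{\sqrt2}\le\ell(z)\le1-|z|,\qquad \psi'(z)\ge2 .
\end{equation}

\subsection{Preliminaries: The Centering Problem}

\begin{definition}[Primal-Dual Space]
A \emph{primal-dual space} with weights $w\in\R^N_{>0}$ is an $N$-dimensional affine space $\cL\subseteq\R^N\times\R^N$ such that
\[
\inner{x-x',y-y'}_w=0\qquad\text{for all }(x,y),(x',y')\in\cL .
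\]
A \emph{center} is a point $x^*\in(-1,1)^N$ with $(x^*,\psi(x^*))\in\cL$. A \emph{query} is a pair $r\in\R^N_{>0}$, $o\in\R^N$. Its \emph{answer} is the point $(x,y)\in\cL$ with $y=rx+o$.
\end{definition}

A query is a square linear system. A solution of the homogeneous system satisfies $\inner{x,rx}_w=0$ and hence vanishes. So the answer exists and is unique. The following theorem is proved in Section~\ref{sec:method}.

\begin{theorem}\label{thm:center}
Let $\cL$ be a primal-dual space, let $0<\delta\le\sigma\le1/4$, and put $I:=[-1+\sigma,1-\sigma]$. Algorithm~\ref{alg} makes $O(\sigma^{-1/2}\log(1/\delta))$ queries and returns $z\in I^N$ and $(\bar x,\bar y)\in\cL$ with the following properties.
\begin{enumerate}
\item[(a)] If $\cL$ has a center $x^*\in I^N$, then $\norm{z-x^*}_w^2\le\delta^2\norm{w}_1$.
\item[(b)] If $\xi,\zeta\in\R^N$ satisfy $|\xi_i|=1-\sigma$, $\xi_i\zeta_i\ge0$ and $|\zeta_i|\le\frac2{3\sigma}$ for all $i$, then
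\[
\inner{\bar x-\xi,\bar y-\zeta}_w\ge-6\norm{w}_1 .
\]
\end{enumerate}
Between queries the algorithm performs $O(1)$ entrywise operations.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
The set $\cL=\{(x,y):Ax=b,\ c+wy\in\im A^\top\}$ is a primal-dual space, and $x^*$ is a center by the optimality conditions. The answer to a query minimizes $\inner{c+wo,x}+\frac12\inner{x,rx}_w$ subject to $Ax=b$. Apply Theorem~\ref{thm:center}(a).
\end{proof}

In the rest of this section we count queries, assuming exact answers. Section~\ref{sec:impl} shows that each query takes $O(1)$ approximate Laplacian solves.

\subsection{Solving Maximum Flow by Centering}

\begin{proposition}\label{prop:flowcut}
The task of Theorem~\ref{thm:flowcut} can be solved with $\tO(\eps^{-1/2})$ queries. If a flow is returned, it satisfies $f_e\ge n^{-O(1)}$ on every arc.
\end{proposition}
\begin{proof}
If $|d_v|>\deg(v)$ for some $v$, then $\{v\}$ or its complement is a violated cut. So assume $|d|\le\deg$. Put
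\[
k:=\lceil\log_2\vol(V)\rceil,\qquad \kappa:=50k,\qquad R:=3\kappa/\eps .
\]
For $x\in\R^E$ let $f(x):=u(1+x)/2$, and let $\ex(x):=d-Bf(x)$ be its excess. We use a coordinate of weight $u_e$ for each arc and a coordinate of weight $\kappa\deg(v)$ for each vertex. Define
\begin{equation}\label{eq:L1}
\cL:=\Bigl\{\Bigl((x,\pi),\ \Bigl(\frac R2B^\top\pi,\ \frac{R\,\ex(x)}{\kappa\deg}\Bigr)\Bigr):\ x\in\R^E,\ \pi\in\R^V\Bigr\}.
\end{equation}
For a difference $(\dot x,\dot\pi)$ of two points, the arcs contribute $\frac R2\inner{u\dot x,B^\top\dot\pi}$ to the inner product, and the vertices contribute $-\frac R2\inner{\dot\pi,B(u\dot x)}$. So $\cL$ is a primal-dual space.

\emph{Computing the center.} Applying $\psi^{-1}$ to the second component in \eqref{eq:L1} gives a continuous map from the closed cube $[-1,1]^{E\cup V}$ into the open cube. By Brouwer's theorem it has a fixed point, which is a center. On the cube we have $|\ex(x)|\le2\deg$, so the second component is bounded by $R$. By \eqref{eq:basic}, the center has slack at least $\sigma:=1/(R+1)$.

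We apply Theorem~\ref{thm:center}(a) with a small enough $\delta=n^{-O(1)}$. All weights are at least $1$, and $\psi$ is $2\sigma^{-2}$-Lipschitz on $I$. We thus obtain $(x,\pi)\in I^{E\cup V}$ such that, for every arc $e=(a,b)$ and every vertex $v$,
\begin{equation}\label{eq:near}
\Bigl|\psi(x_e)-\frac R2(\pi_a-\pi_b)\Bigr|\le\frac14,\qquad
\Bigl|\psi(\pi_v)-\frac{R\,\ex_v}{\kappa\deg(v)}\Bigr|\le\frac14 .
\end{equation}
The flow $f:=f(x)$ satisfies $\sigma u/2\le f\le u$. If $\norm{\pi}_\infty\le2/3$, then $|\psi(\pi_v)|\le12/5$. Hence $|\ex_v|\le3\kappa\deg(v)/R=\eps\deg(v)$, and we return $f$.

\emph{Finding a cut.} Otherwise we may assume that $\pi_v>2/3$ for some $v$. Indeed, reversing all arcs and negating $d$ and $\pi$ preserves \eqref{eq:near} and replaces violated cuts by their complements. We apply ball growing, as in~\cite{HRW17}, to the level sets $S_\tau:=\{v:\pi_v>\tau\}$.

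For $e=(a,b)$, define $\waste(e):=u_e-f_e$ if $\pi_a>\pi_b$, and $\waste(e):=f_e$ otherwise. Let $\loss(\tau)$ be the total waste of the arcs with exactly one endpoint in $S_\tau$. Summing the excess over $S_\tau$ gives
\begin{equation}\label{eq:level}
d(S_\tau)-u(\partial^+S_\tau)=\ex(S_\tau)-\loss(\tau).
\end{equation}
If $\pi_a>\pi_b$, then \eqref{eq:near} and the inequality $\psi(z)(1-z)\le1$ give
\[
|\pi_a-\pi_b|\cdot\waste(e)\le\frac2R\Bigl(\psi(x_e)+\frac14\Bigr)\cdot\frac{u_e(1-x_e)}2\le\frac{2u_e}R .
\]
In the other case the same bound follows with $-x_e$ in place of $x_e$.

Split $[1/3,2/3]$ into $k$ equal intervals. We have $\vol(S_{2/3})\ge1$ and $\vol(S_{1/3})\le2^k$. So one of the intervals, say $[\tau_0,\tau_1]$, has $\vol(S_{\tau_0})\le2\vol(S_{\tau_1})$. Only arcs with an endpoint in $S_{\tau_0}$ contribute to the loss on this interval. Therefore
\[
\int_{\tau_0}^{\tau_1}\loss(\tau)\,d\tau\le\frac{2\vol(S_{\tau_0})}R\le\frac{4\vol(S_{\tau_1})}R .
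\]
The interval has length $1/(3k)$, so $\loss(\tau)\le24k\vol(S_{\tau_1})/R$ on at least half of it. On the other hand, $\psi(1/3)=3/4$. By \eqref{eq:near}, every $v\in S_{1/3}$ has $\ex_v\ge\kappa\deg(v)/(2R)$. Hence $\ex(S_\tau)\ge25k\vol(S_{\tau_1})/R$ on the whole interval.

By \eqref{eq:level}, a uniformly random $\tau\in[1/3,2/3]$ gives a violated cut with probability at least $1/(2k)$. We test $O(k\log n)$ independent thresholds.
\end{proof}

\begin{proposition}\label{prop:maxflow}
The task of Theorem~\ref{thm:maxflow} can be solved with $\tO((\eps\Phi)^{-1/2})$ queries.
\end{proposition}
\begin{proof}
Suppose first that $\Phi$ is known. For a guess $\lambda$ of the congestion, run Proposition~\ref{prop:flowcut} on $d/\lambda$ with accuracy $\eps\Phi$. It returns a flow when $\lambda$ is polynomially large, and a cut when $\lambda$ is polynomially small. Binary search over the powers of $1+\eps$ finds a value $\lambda$ that returned a flow $f$, such that $\lambda/(1+\eps)$ returned a cut $S$. Then $d(S)/u(\partial^+S)>\lambda/(1+\eps)$.

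The flow $\lambda f$ leaves a demand $d'$ with $|d'|\le\gamma\Phi\deg$, where $\gamma=\eps\lambda$. For every set $Q$,
\[
d'(Q)=-d'(V\setminus Q)\le\gamma\Phi\min\{\vol(Q),\vol(V\setminus Q)\}\le\gamma\,u(\partial^+Q).
\]
So $d'/\gamma$ has no violated cut, and Proposition~\ref{prop:flowcut} with accuracy $\Phi/2$ returns a flow. Adding $\gamma$ times that flow raises the congestion by at most $\gamma$, and leaves a demand of the same kind with $\gamma/2$ in place of $\gamma$.

After $O(\log n)$ repetitions, the $\ell_1$ norm of the remaining demand is below both $\eps\lambda$ and $\lambda\min_ef_e$. We route it along a spanning tree, ignoring directions. The total flow is nonnegative, routes $d$, and has congestion at most $(1+3\eps)\lambda$. Rescaling $\eps$ by a constant proves the claim.

If $\Phi$ is unknown, we try the guesses $1,\frac12,\frac14,\dots$ until the procedure completes and the cut certifies the flow. Every guess that is at most $\Phi$ succeeds, and the costs form a geometric series.
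\end{proof}

\begin{proposition}\label{prop:st}
The task of Theorem~\ref{thm:general}(a) can be solved with $\tO(\sqrt{h/\eps})$ queries.
\end{proposition}
\begin{proof}
Put $R:=4h\ln(4/\eps)/\eps$ and $w:=u$, and define
\begin{equation}\label{eq:L2}
\cL:=\{(x,B^\top\phi):\ ux\text{ is an $s$-$t$ flow},\ \phi_s=R,\ \phi_t=0\}.
\end{equation}
This space has dimension $(m-n+2)+(n-2)=m$. For a difference of two points, $B(u\dot x)$ is supported on $\{s,t\}$ and $\dot\phi$ vanishes there. So $\cL$ is a primal-dual space.

Let $x^*$ minimize $\sum_eu_e\beta(x_e)-R\cdot\val(ux)$ over all $x\in(-1,1)^E$ for which $ux$ is an $s$-$t$ flow. The optimality conditions say that $\psi(x^*)=B^\top\phi$ for some $\phi$ with $\phi_s=R$ and $\phi_t=0$. So $x^*$ is a center.

Every edge whose endpoints have different potentials carries positive flow towards the lower one. If $\max\phi>R$, the set of maximizers would contain neither $s$ nor $t$ and would have positive net outflow, which is impossible. Likewise $\min\phi\ge0$. Hence $|\psi(x^*)|\le R$, and the center has slack at least $\sigma:=1/(R+1)$.

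Let $f^\circ$ attain $F_h$, and put $x^\circ:=(1-\eps/4)f^\circ/u$. By convexity, $u_e\beta(x^\circ_e)\le|f_e^\circ|\,\beta(1-\eps/4)\le|f^\circ_e|\ln(4/\eps)$. Comparing $x^*$ with $x^\circ$ and using $\beta\ge0$ gives
\[
\val(ux^*)\ge(1-\eps/4)F_h-\frac{hF_h\ln(4/\eps)}R=(1-\eps/2)F_h .
\]
We compute $z$ by Theorem~\ref{thm:center}(a), and send the imbalance of $uz$ at each vertex other than $s$ and $t$ to $t$ along a spanning tree. For a small enough $\delta=n^{-O(1)}$, the resulting $s$-$t$ flow is within $\min\{\sigma,\eps/2\}$ of $ux^*$ in $\ell_1$ norm. So it is feasible and loses at most $\eps/2$ in value. This suffices if $F_h\ge1$. Otherwise no $s$-$t$ path has at most $h$ edges, so $F_h=0$. We return the better of our flow and the zero flow.
\end{proof}

\subsection{Solving Transshipment by Centering}

For transshipment we have a bound on an optimal solution, but no bound on the slack of a center. We therefore use part (b) of Theorem~\ref{thm:center}. The argument applies to any $\ell_1$ regression problem.

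\begin{proposition}\label{prop:l1}
Let $c\in\R^N_{>0}$. Suppose that $\min\{\sum_ic_i|f_i|:Af=d\}$ has an optimal solution $f^*$ with $\norm{f^*}_\infty\le U$. Given $U>0$ and $\sigma\in(0,1/4]$, one can find $\bar f$ with $A\bar f=d$ and
\[
\sum_ic_i|\bar f_i|\le\OPT+48\sigma U\norm{c}_1
\]
using $O(\sigma^{-1/2}\log(1/\sigma))$ queries, each of which is a weighted least-squares problem.
\end{proposition}
\begin{proof}
Put $w:=c$ and consider the primal-dual space
\begin{equation}\label{eq:L3}
\cL:=\{(x,y):\ cx\in\im A^\top,\ 3\sigma U\cdot Ay=d\}.
\end{equation}
The answer to a query minimizes $\sum_ic_i(y_i-o_i)^2/r_i$ subject to the constraint on $y$. We apply Theorem~\ref{thm:center} with $\delta=\sigma$ and return $\bar f:=3\sigma U\bar y$.

Let $y^*:=f^*/(3\sigma U)$. Then $|y^*|\le1/(3\sigma)$ and $\bar y-y^*\in\ker A$, so $\inner{\bar x,\bar y}_c=\inner{\bar x,y^*}_c$. Theorem~\ref{thm:center}(b) can therefore be written as
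\begin{equation}\label{eq:H}
\sum_ic_i\bigl[\xi_i(\bar y_i-\zeta_i)+\bar x_i(\zeta_i-y_i^*)\bigr]\le6\norm{c}_1 .
\end{equation}
Choose signs $\chi_i\in\{\pm1\}$ with $\chi_i\bar y_i=|\bar y_i|$, and let $J:=\{i:\chi_iy^*_i\ge0\}$. We average \eqref{eq:H} over two admissible choices of $(\xi,\zeta)$.
\begin{itemize}
\item For $i\in J$, both choices are $((1-\sigma)\chi_i,\,y_i^*)$. The bracket equals $(1-\sigma)(|\bar y_i|-|y^*_i|)$.
\item For $i\notin J$, the choices are $((1-\sigma)\chi_i,\,0)$ and $(-(1-\sigma)\chi_i,\,2y_i^*)$. The average of the two brackets is $-(1-\sigma)|y_i^*|$.
\end{itemize}
Since $1-\sigma\ge3/4$, we obtain
\begin{equation}\label{eq:J}
\sum_{i\in J}c_i|\bar y_i|\le\sum_ic_i|y^*_i|+8\norm{c}_1 .
\end{equation}
By optimality of $f^*$, there is $g\in[-1,1]^N$ with $cg\in\im A^\top$ and $gy^*=|y^*|$. For $i\notin J$ this forces $g_i=-\chi_i$. Hence
\[
\sum_ic_i|y_i^*|=\inner{g,y^*}_c=\inner{g,\bar y}_c\le\sum_{i\in J}c_i|\bar y_i|-\sum_{i\notin J}c_i|\bar y_i| .
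\]
Together with \eqref{eq:J}, this shows that $\sum_{i\notin J}c_i|\bar y_i|\le8\norm{c}_1$. We add this to \eqref{eq:J} and multiply by $3\sigma U$.
\end{proof}

\section{The Inertial Newton Method and Its Implementation}\label{sec:method}

In this section we prove Theorem~\ref{thm:center}, and then the main theorems. Throughout,
\[
\theta:=\sqrt\sigma\le\frac12,\qquad \eta:=\frac\theta{40+\theta},\qquad\text{so that}\qquad\frac1\eta-1=\frac{40}\theta .
\]
For $z\in I$, the bounds \eqref{eq:basic} give $|\sigma\psi(z)|\le1$ and $\sigma/\sqrt2\le\ell(z)\le1$.

\textbf{Roadmap.} Section~\ref{sec:sc} records the property of the barrier that we need. Section~\ref{sec:alg} defines the method and analyzes it one coordinate at a time. Section~\ref{sec:impl} treats inexact answers and the three models of computation.

\subsection{Preliminary: Self-Concordance}\label{sec:sc}

The following estimates are standard~\cite{NN94}. We state them in a form that is symmetric between primal and dual displacements.

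\begin{fact}\label{fact:sc}
Let $z,z'\in(-1,1)$ and $\ell:=\ell(z)$. Let $\rho$ and $\rho'$ be the two numbers
\[
(z'-z)/\ell\qquad\text{and}\qquad\ell\cdot(\psi(z')-\psi(z)),
\]
in either order. They have the same sign, and $|\rho'|\ge|\rho|/(1+|\rho|)$. If $|\rho|\le1/2$, then also
\[
|\rho'-\rho|\le2\rho^2\qquad\text{and}\qquad1-|\rho|\le\frac{\ell(z')}{\ell}\le\frac1{1-|\rho|} .
\]
\end{fact}
\begin{proof}
We have $|\psi''|\le2(\psi')^{3/2}$, so $|\ell'|\le1$ and $|(1/\ell)'|\le\psi'$. Let $\lambda:=\ell(z')/\ell$ if $\rho$ is the first number, and $\lambda:=\ell/\ell(z')$ if it is the second. In both cases $|\lambda-1|\le|\rho|$, and $d\rho'/d\rho=\lambda^{-2}$ as $z'$ varies. Integrating gives $|\rho'|\ge|\rho|/(1+|\rho|)$, and also $|\rho'|\le|\rho|/(1-|\rho|)$ when $|\rho|<1$. The claims follow.
\end{proof}

\subsection{Dimension-Free Centering}\label{sec:alg}

\subsubsection{The algorithm}

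Each coordinate keeps a position $z\in I$ and a velocity $\nu\in[-\frac14,\frac14]$. We omit the index of the coordinate and write $\ell=\ell(z)$. The state represents the point
\[
p:=z+\theta\nu,\qquad q:=\sigma\psi(z)+\theta\nu .
\]
A number $\rho\in\R$ determines the displacements
\begin{equation}\label{eq:disp}
\Delta p:=(\ell+\theta)\rho-\theta\nu,\qquad \Delta q:=(\sigma/\ell+\theta)\rho-\theta\nu .
\end{equation}
We look for a point $(x,y)\in\cL$ such that, in every coordinate, these displacements cover an $\eta$ fraction of the way to $(x,\sigma y)$:
\begin{equation}\label{eq:line}
x=p+\Delta p/\eta,\qquad\sigma y=q+\Delta q/\eta .
\end{equation}
Eliminating $\rho$ shows that \eqref{eq:line} is the line $y=rx+o$, where
\begin{equation}\label{eq:query}
\sigma r=\frac\theta\ell,\qquad\sigma o=q-\frac\theta\ell\,p+\frac{\theta\nu}\eta\Bigl(\frac\theta\ell-1\Bigr).
\end{equation}
So one query finds this point.

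\begin{algorithm}[ht]
\caption{\textsf{InertialNewton}$(\cL,\sigma,\delta)$}\label{alg}
\begin{algorithmic}[1]
\State $z\gets0$, $\nu\gets0$, $T\gets\lceil\eta^{-1}\ln(1/(\sigma\delta^2))\rceil$.
\For{$j=1,\dots,T$}
  \State Let $(x^j,y^j)$ be the answer to the query \eqref{eq:query}.
  \For{each coordinate in parallel}
    \State $\rho\gets(\eta(x^j-p)+\theta\nu)/(\ell+\theta)$.
    \If{$|\rho|>1/2$} \Comment{Reject.}
      \State $\hat z\gets z$ and $\nu'\gets0$.
    \Else \Comment{Accept.}
      \State $\hat z\gets z+\ell\rho$ if $\ell\ge\theta$, and $\hat z\gets\psi^{-1}(\psi(z)+\rho/\ell)$ otherwise.
      \State $\nu'\gets\rho(1-|\rho|)$.
    \EndIf
    \State Let $z'$ be the point of $I$ closest to $\hat z$, and set $(z,\nu)\gets(z',\nu')$.
  \EndFor
\EndFor
\State Let $(\bar x,\bar y)$ be the average of the $(x^j,y^j)$, with weights proportional to $(1-\eta)^{T-j}$.
\State \Return $z$ and $(\bar x,\bar y)$.
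\end{algorithmic}
\end{algorithm}

Here $\psi^{-1}(y)=y/(1+\sqrt{1+y^2})$. Since $\ell\le1-|z|$, the point $\hat z$ always lies in $(-1,1)$.

\subsubsection{One step in one coordinate}

The next three lemmas do not refer to $\cL$, and $\rho$ may be any real number. Primes denote quantities after the step. Define the \emph{mass} and the \emph{kinetic energy} by
\[
M:=2+\frac\ell\theta+\frac\theta\ell\in\Bigl[4,\frac4\theta\Bigr],\qquad K:=\frac\sigma2M\nu^2 .
\]
Let $\hat p:=\hat z+\theta\nu'$ and $\hat q:=\sigma\psi(\hat z)+\theta\nu'$ describe the new point before the projection to $I$. It misses its target by
\begin{align*}
e_p&:=\hat p-p-\Delta p=(\hat z-z-\ell\rho)+\theta(\nu'-\rho),\\
e_q&:=\hat q-q-\Delta q=\sigma\bigl(\psi(\hat z)-\psi(z)-\rho/\ell\bigr)+\theta(\nu'-\rho).
\end{align*}
Put $\err:=|e_p|+|e_q|$. We first show that the product of the displacements pays for this error at rate $\theta$.

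\begin{lemma}[Energy]\label{lem:energy}
We have $\Delta p\,\Delta q\ge K'-(1-\frac\theta4)K+\frac\theta{10}\err$. Moreover, $-e_pe_q\le\err/8$ and $|\sigma\psi(\hat z)|\le2$.
\end{lemma}
\begin{proof}
The sum and the product of $1+\ell/\theta$ and $1+\theta/\ell$ both equal $M$. So \eqref{eq:disp} gives
\[
\Delta p\,\Delta q=\sigma(M\rho^2-M\rho\nu+\nu^2)=\frac\sigma2M\rho^2-K+\sigma\Bigl(\frac M2(\rho-\nu)^2+\nu^2\Bigr).
\]
We have $M\ge4$ and $2(\rho-\nu)^2+\frac12\nu^2=\frac25\rho^2+\frac1{10}(4\rho-5\nu)^2$. Also $\frac\sigma2\nu^2=K/M\ge\frac\theta4K$. Therefore
\[
\Delta p\,\Delta q\ge\frac\sigma2M\rho^2+\frac25\sigma\rho^2-\Bigl(1-\frac\theta4\Bigr)K .
\]
It remains to show that the first two terms sum to at least $K'+\frac\theta{10}\err$.

\emph{Rejected step.} Here $K'=0$, $e_p=-(\ell+\theta)\rho$ and $e_q=-(\sigma/\ell+\theta)\rho$. Hence $\err=\theta M|\rho|\le2\theta M\rho^2$, and so $\frac\sigma2M\rho^2\ge\frac\theta4\err$. The other two claims hold because $e_pe_q\ge0$ and $\hat z\in I$.

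\emph{Accepted step.} If $\ell\ge\theta$, the first term of $e_p$ vanishes. By Fact~\ref{fact:sc}, the first term of $e_q$ has absolute value at most $2\rho^2\sigma/\ell\le2\theta\rho^2$. If $\ell<\theta$, the first term of $e_q$ vanishes, and that of $e_p$ has absolute value at most $2\rho^2\ell\le2\theta\rho^2$. Since $|\nu'-\rho|=\rho^2$, in both cases $\err\le4\theta\rho^2$. That is, $\frac25\sigma\rho^2\ge\frac\theta{10}\err$.

The point $z'$ lies between $z$ and $\hat z$, so Fact~\ref{fact:sc} gives $M'\le M/(1-|\rho|)$. By the choice of $\nu'$, we get $K'\le\frac\sigma2M\rho^2$.

Finally, $\err\le\theta\le1/2$ implies $|e_pe_q|\le\err^2/4\le\err/8$. Also $|\sigma\psi(\hat z)|\le1+\sigma|\rho|/\ell+2\theta\rho^2\le2$.
\end{proof}

Fix a \emph{comparison point} $(\xi,\zeta)\in I\times\psi(I)$, which the algorithm does not need to know. Define the potential
\[
\Psi:=(p-\xi)(q-\sigma\zeta)+\frac{40}\theta K .
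\]

\begin{lemma}[Progress]\label{lem:step}
If $(x,y)$ and $\rho$ are related by \eqref{eq:line}, then
\[
\Psi'\le(1-\eta)\Psi+\eta\sigma(x-\xi)(y-\zeta).
\]
\end{lemma}
\begin{proof}
Put $a:=p-\xi$ and $b:=q-\sigma\zeta$. By \eqref{eq:line}, $\sigma(x-\xi)(y-\zeta)=(a+\Delta p/\eta)(b+\Delta q/\eta)$. Expanding both products gives
\begin{equation}\label{eq:identity}
(a+\Delta p)(b+\Delta q)=(1-\eta)ab+\eta\sigma(x-\xi)(y-\zeta)-\frac{40}\theta\,\Delta p\,\Delta q .
\end{equation}
By Lemma~\ref{lem:energy}, both $|\hat p-\xi|$ and $|\hat q-\sigma\zeta|$ are at most $3+\frac18$. Hence
\begin{equation}\label{eq:error}
(\hat p-\xi)(\hat q-\sigma\zeta)-(a+\Delta p)(b+\Delta q)=(\hat p-\xi)e_q+(\hat q-\sigma\zeta)e_p-e_pe_q\le4\,\err .
\end{equation}
The projection to $I$ does not increase the product. Indeed, suppose $\hat z>1-\sigma$. Then the step was accepted with $\rho>0$, so $\nu'>0$. Since $z'$ is the right endpoint of $I$, we have
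\[
0\le p'-\xi\le\hat p-\xi\qquad\text{and}\qquad0\le q'-\sigma\zeta\le\hat q-\sigma\zeta .
\]
The case $\hat z<-1+\sigma$ is symmetric. Combining this with \eqref{eq:identity} and \eqref{eq:error} gives
\[
\Psi'\le(1-\eta)ab+\eta\sigma(x-\xi)(y-\zeta)+\frac{40}\theta\Bigl(K'+\frac\theta{10}\err-\Delta p\,\Delta q\Bigr).
\]
By Lemma~\ref{lem:energy}, the last bracket is at most $(1-\frac\theta4)K\le(1-\eta)K$.
\end{proof}

The point $(p,q)$ is off the curve, so the first term of $\Psi$ can be negative. The kinetic energy compensates for this.

\begin{lemma}[Lower Bounds]\label{lem:lower}
\leavevmode
\begin{enumerate}
\item[(a)] If $\zeta=\psi(\xi)$, then $\Psi\ge\sigma(z-\xi)^2$.
\item[(b)] If $|\xi|=1-\sigma$ and $\xi\zeta\ge0$, then $\Psi\ge-3\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $X:=z-\xi$ and $Y:=\sigma(\psi(z)-\zeta)$. Both have absolute value at most $2$. Since $\frac{40}\theta K\ge20(\ell+\sigma/\ell)\nu^2$, completing two squares gives
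\begin{equation}\label{eq:young}
\Psi\ge XY+\bigl(\theta\nu X+20\ell\nu^2\bigr)+\Bigl(\theta\nu Y+20\frac\sigma\ell\nu^2\Bigr)\ge XY-\frac{\sigma X^2}{80\ell}-\frac{\ell Y^2}{80}.
\end{equation}

(a) Here $X$ and $Y$ have the same sign. Fact~\ref{fact:sc}, applied to $z$ and $\xi$ with both choices of $\rho$, gives
\[
\frac{\ell|Y|}\sigma\ge\frac{|X|}{\ell+|X|}\ge\frac{|X|}3,\qquad
\frac{|X|}\ell\ge\frac{|Y|}{\sigma/\ell+|Y|}\ge\frac{|Y|}4 .
\]
Thus $\sigma X^2/\ell\le3XY$ and $\ell Y^2\le4XY$. By \eqref{eq:young} and $\psi'\ge2$, we get $\Psi\ge XY/2\ge\sigma X^2$.

(b) By symmetry, assume $\xi=1-\sigma$. Then $X\le0$ and $0\le\sigma\zeta\le1$. Let $\mu:=1-|z|$, so that $\mu\le1-z=|X|+\sigma$. By \eqref{eq:basic},
\[
\ell Y^2\le2\mu(\sigma\psi(z))^2+2\mu(\sigma\zeta)^2\le4\sigma+2|X|\sigma\zeta,
\qquad
\frac{X^2}{80\ell}\le\frac{|X|}\mu .
\]
We substitute these bounds and $XY=|X|\sigma\zeta-|X|\sigma\psi(z)$ into \eqref{eq:young}, and obtain
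\[
\Psi\ge-\sigma|X|\Bigl(\psi(z)+\frac1\mu\Bigr)-\frac\sigma{20}.
\]
Since $\frac1\mu\le\frac1{1-z}+\frac1{1+z}$, the bracket is at most $\frac2{1-z}$. Finally, $|X|\le1-z$, so $\Psi\ge-3\sigma$.
\end{proof}

\subsubsection{Summing over the coordinates}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
The number of queries is $T=O(\sigma^{-1/2}\log(1/\delta))$, and $(1-\eta)^T\le\sigma\delta^2$. Fix $\xi\in I^N$ and $\zeta\in\psi(I)^N$. Initially, coordinate $i$ has potential $\sigma\xi_i\zeta_i\le1$. We iterate Lemma~\ref{lem:step} and sum with weights $w$. The final potentials satisfy
\begin{equation}\label{eq:sum}
\sum_iw_i\Psi_i\le\sigma\delta^2\norm{w}_1+\sigma\sum_{j=1}^T\eta(1-\eta)^{T-j}\inner{x^j-\xi,y^j-\zeta}_w .
\end{equation}

(a) Take $(\xi,\zeta)=(x^*,\psi(x^*))$. This point lies in $\cL$, so every inner product in \eqref{eq:sum} vanishes. By Lemma~\ref{lem:lower}(a), the left side is at least $\sigma\norm{z-x^*}_w^2$.

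(b) Since $\sigma\psi(1-\sigma)\ge6/7$, the given $\zeta$ lies in $\psi(I)^N$. For a fixed $(x',y')\in\cL$, every $(x,y)\in\cL$ satisfies
\[
\inner{x,y}_w=\inner{x,y'}_w+\inner{x',y}_w-\inner{x',y'}_w .
\]
So $\inner{x-\xi,y-\zeta}_w$ is an affine function on $\cL$, and the sum over $j$ in \eqref{eq:sum} equals
\[
(1-(1-\eta)^T)\,\inner{\bar x-\xi,\bar y-\zeta}_w .
\]
By Lemma~\ref{lem:lower}(b), this is at least $-4\norm{w}_1$. The claim follows because $1-(1-\eta)^T\ge3/4$.
\end{proof}

\subsection{Parallel and Distributed Implementation}\label{sec:impl}

\subsubsection{Inexact answers}

Lemma~\ref{lem:step} holds for every point of the query line, so numerical errors are not amplified from step to step.

\begin{lemma}\label{lem:inexact}
Suppose that $\cL$ contains a point with all entries bounded by $P\ge1$ in absolute value. Suppose that, in place of each answer $(x,y)$, Algorithm~\ref{alg} receives $(\tilde x,r\tilde x+o)$ with $\norm{\tilde x-x}_\infty\le\gamma\le1$. Then both inequalities of Theorem~\ref{thm:center} hold up to an additive error $O(\gamma P\sigma^{-3})\norm{w}_1$. Here $(\bar x,\bar y)$ denotes the average of the exact answers, and the computed average differs from it by $O(\gamma\sigma^{-2})$ in each entry.
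\end{lemma}
\begin{proof}
By \eqref{eq:query}, $\theta\le\sigma r\le2/\theta$ and $|\sigma o|=O(1/\theta)$. Let $(x^\circ,y^\circ)$ be the given point, and let $g:=\sigma(y^\circ-rx^\circ-o)$. Then $\norm{g}_\infty=O(P/\theta)$. The exact answer satisfies
\[
\sigma r(x-x^\circ)=\sigma(y-y^\circ)+g .
\]
Taking the inner product with $x-x^\circ$ gives $\theta\norm{x-x^\circ}_w\le\norm{g}_w$. It follows that $\norm{x}_w$ and $\norm{\sigma y}_w$ are $O(P\theta^{-3})\norm{w}_1^{1/2}$.

The received pair differs from the exact one by at most $\gamma$ in $x$ and by at most $2\gamma/\theta$ in $\sigma y$. Inequality \eqref{eq:sum} holds for the received pairs. By Cauchy--Schwarz, replacing them with the exact answers changes its right side by $O(\gamma P\theta^{-4})\norm{w}_1$. The rest of the proof of Theorem~\ref{thm:center} is unchanged, and it divides this error by $\Theta(\sigma)$.
\end{proof}

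\subsubsection{Answering queries with Laplacian solvers}

\begin{fact}\label{fact:solver}
Let $L$ be the Laplacian of a connected graph with weights in $[n^{-O(1)},n^{O(1)}]$, let $b$ have zero sum, and let $\gamma=n^{-O(1)}$. With high probability, one can compute $\phi$ with $\norm{\phi-L^+b}_L\le\gamma\norm{L^+b}_L$, where $\norm{\phi}_L^2=\phi^\top L\phi$, in each of the following settings:
\begin{itemize}
\item in PRAM, with $\tO(1)$ depth and $\tO(m)$ work~\cite{PS14};
\item in CONGEST, in $n^{o(1)}(D+\sqrt n)$ rounds~\cite{FGL21};
\item in HYBRID, in $n^{o(1)}$ rounds~\cite{ALH22}.
\end{itemize}
\end{fact}

\begin{lemma}\label{lem:queries}
For the spaces \eqref{eq:L1}, \eqref{eq:L2}, and \eqref{eq:L3} with $A=B$ and $U\in[n^{-O(1)},n^{O(1)}]$, each query of Algorithm~\ref{alg} can be answered to any inverse polynomial accuracy with $O(1)$ calls to Fact~\ref{fact:solver}.
\end{lemma}
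\begin{proof}
For \eqref{eq:L3}, write $x=B^\top\phi/c$. The query becomes
\[
B\diag(r/c)B^\top\phi=d/(3\sigma U)-Bo .
\]

For \eqref{eq:L2}, write $x=(B^\top\phi-o)/r$. The query becomes
\[
B\diag(u/r)B^\top\phi=B(uo/r)+\alpha(1_s-1_t),\qquad\phi_s-\phi_t=R,
\]
with an unknown scalar $\alpha$. We solve for the two terms on the right separately and then choose $\alpha$. This divides by an effective resistance, which is at least $n^{-O(1)}$.

For \eqref{eq:L1}, split $r$ and $o$ into their arc and vertex parts, and substitute $x=(\frac R2B^\top\pi-o^E)/r^E$. We obtain $(L+C)\pi=b$ for a known vector $b$, where
\[
L=\tfrac R4B\diag(u/r^E)B^\top,\qquad C=\diag(\kappa\deg\cdot r^V/R).
\]
Take two copies of the weighted graph of $L$, and join the two copies of each vertex $v$ by an edge of weight $C_{vv}/2$. The Laplacian of this graph maps $(\pi,-\pi)$ to $(b,-b)$. The graph has diameter at most $D+1$, and the original network simulates it with constant overhead.

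In all three cases, \eqref{eq:query} shows that the weights lie in $[n^{-O(1)},n^{O(1)}]$ and that the right sides are polynomially bounded. So inverse polynomial error in Fact~\ref{fact:solver} gives inverse polynomial entrywise error in the answer. For the same reason, the input and output of the solver may be rounded to $O(\log n)$ bits.
\end{proof}

\subsubsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:flowcut}--\ref{thm:distributed}]
Propositions~\ref{prop:flowcut}, \ref{prop:maxflow} and~\ref{prop:st} give the required numbers of queries for Theorems~\ref{thm:flowcut}, \ref{thm:maxflow} and~\ref{thm:general}(a). They need the center only to inverse polynomial accuracy. Their spaces contain the polynomially bounded point $(x^*,\psi(x^*))$. By Lemma~\ref{lem:inexact}, the answers provided by Lemma~\ref{lem:queries} suffice.

For Theorem~\ref{thm:general}(b), optimal flows are acyclic and $d$ is integral, so $1/m\le\norm{f^*}_\infty\le\norm{d}_1$. We run Proposition~\ref{prop:l1} with $\sigma=\eps/100$ for every power of two $U$ in $[1/m,2\norm{d}_1]$. Each of these spaces contains the polynomially bounded point $(0,f^*/(3\sigma U))$, so Lemma~\ref{lem:inexact} applies. Each run yields a flow that routes $d$ up to an inverse polynomial error, which we correct along a spanning tree. We return the cheapest of these flows. For the guess with $\norm{f^*}_\infty\le U\le2\norm{f^*}_\infty$, the cost exceeds $\OPT$ by at most $0.96\,\eps\norm{f^*}_\infty\norm{c}_1$ plus an arbitrarily small inverse polynomial.

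Apart from Laplacian solves, the algorithms use entrywise operations, products with $B$ and $B^\top$, global sums and maxima, and routing along a spanning tree. The last operation is a subtree-sum computation, which is exact once the flow is rounded to multiples of $n^{-O(1)}$. In the distributed models, both endpoints of an edge keep its state and update it from the same rounded values. Each of these operations takes $\tO(1)$ Minor-Aggregation rounds~\cite{RGH22}. One such round costs $\tO(1)$ depth and $\tO(m)$ work in PRAM, $\tO(D+\sqrt n)$ rounds in CONGEST, and $\tO(1)$ rounds in HYBRID; these simulations are collected in~\cite[Section~3.1]{GKZ25}. Multiplying the number of queries by the bounds of Fact~\ref{fact:solver} proves the theorems.
\end{proof}

\end{document}
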